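\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}

\def\proof{\smallskip\noindent {\it Proof: \ }}
\def\endproof{\hfill$\square$\medskip}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\B{\mathcal{B}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\supp}{\operatorname{supp}}

\title{A Hopf--Stiefel bound for manifolds with few vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use the equivariant topology of the deleted join to bound from below the
number $n$ of vertices of a triangulated $d$-manifold, with or without boundary
and with arbitrary torsion in its homology. We show that
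(i) a nonzero mod 2 Betti number in degree $0<j<d$ forces
$n\geq d+2+j\circ(d-j)$, where $\circ$ is the Hopf--Stiefel function, and
one more vertex is needed if the manifold is closed;
(ii) for infinitely many $d$, the smallest closed $d$-manifold that is not a
mod 2 homology sphere has $2d+2$ or $2d+3$ vertices; and
(iii) a nonzero rational Betti number in such a degree forces
$n>\frac{29}{19}d-2\log_2d$. Thus the constant $3/2$ in the bound of Brehm and
K\"uhnel is not the right one for rational homology.
\end{abstract}

\section{Introduction}
This paper is about the number of vertices that a triangulated manifold needs
in order to carry any homology. We describe the results here and postpone
the definitions to Section 2.

The classical answer is due to Brehm and K\"uhnel \cite{BK}: a closed
combinatorial $d$-manifold other than the sphere has at least $3d/2+3$
vertices. Novik \cite{N98} extended this to homology manifolds. Novik and Swartz
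\cite{NS} obtained the same threshold from K\"uhnel's inequality for the middle
Betti number. They also proved Kalai's conjecture that if a $2k$-manifold has
homology only in degrees $0$, $k$ and $2k$, then its face numbers are at least
those of a possibly nonexistent manifold with $3k+3$ vertices. The smallest
known infinite families are much larger. K\"uhnel's sphere bundles over the
circle \cite{Ku} have $2d+3$ vertices, and the sphere products of Klee and Novik
\cite{KN} have $2d+4$. We know of no published improvement of the leading
term $3d/2$ that applies to general manifolds.

Our first result concerns mod 2 homology. Let $\Delta$ be a closed
$d$-manifold with $n$ vertices and $H_j(\Delta;\F_2)\neq0$, where $0<j<d$.
The known bound is $n\geq d+3+\max(j,d-j)$. We prove that
$$n\geq d+3+j\circ(d-j).$$
Here $\circ$ is the function that Hopf \cite{Hopf} and Stiefel introduced to
obstruct nonsingular bilinear maps. The inequality is attained by the minimal
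triangulations of manifolds like the four projective planes. When $d-1$ is a
power of two it gives $n\geq 2d+2$ for every $j$, one less than K\"uhnel's
example. We deduce it from a similar inequality for manifolds with boundary.

When $d$ is close to a power of two from below, the Hopf--Stiefel function may
gain almost nothing. Our second result covers every dimension. If
$H_j(\Delta;\Q)\neq0$ for some $0<j<d$, then
$$n>\tfrac{29}{19}\,d-2\log_2 d,$$
whatever the torsion in the homology of $\Delta$. Along the way we show that
such a manifold with at most $(2-\epsilon)d$ vertices must have an
exponentially large 2-torsion subgroup. We do not reach the constant 2 in
general, and our method says nothing about manifolds whose only homology is
odd torsion.

The proofs do not use face rings. They start from the observation that the
deleted join of $\Delta$ lies in $\R^n$, while its equivariant homology is
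governed by the tangent spheres of $\Delta$. Deleted joins are a standard tool
\cite{Mat}, and Frick and Harrison \cite{FH} relate them to nonsingular bilinear
maps in another setting. The obstruction we extract is of the kind found by
Haefliger \cite{Hae} for double points, and we compute it by localizing power
operations as in Quillen \cite{Qu}. The use of a cohomology theory of height two
follows the nonimmersion theorems of Astey \cite{As} and Davis \cite{Da}. The idea of
bounding differentials by cohomology operations goes back to Buchstaber \cite{Bu}.

The paper is arranged as follows. Section 2 collects background. In Section 3 we
filter the join of a manifold with itself and derive one relation between
Euler classes. Section 4 evaluates this relation in mod 2 cohomology. Section 5
evaluates it in Morava $E$-theory, and ends with examples and a conjecture.

\section{Homology manifolds and Borel cohomology}
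Here we fix our conventions and list the facts from topology that we need.

Let $\Delta$ be a simplicial complex on $[n]=\{1,\ldots,n\}$. The {\em link} of
a face $\tau$ is $\lk\tau=\{\rho:\rho\cap\tau=\emptyset,\ \rho\cup\tau\in\Delta\}$.
A pure $d$-dimensional complex is a {\em homology manifold} if for every nonempty
face $\tau$ the group $\tilde H_i(\lk\tau;\F_2)$ is zero for $i<d-|\tau|$ and has
dimension at most one for $i=d-|\tau|$. It is {\em closed} if this dimension is
always one. Every triangulation of a compact topological manifold, with or
without boundary, is a homology manifold.

For $r,s\geq1$, the {\em Hopf--Stiefel number} $r\circ s$ is the least $m$ such
that $(x+y)^m$ lies in the ideal $(x^r,y^s)$ of $\F_2[x,y]$. Clearly
$r\circ s\geq\max(r,s)$. Since all coefficients of $(x+y)^{2^a-1}$ are odd,
\begin{equation}\label{HS}
r\circ s\geq 2^a\quad\mbox{whenever}\quad r+s>2^a.
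\end{equation}

Throughout, $E$ is one of two $E_\infty$ ring spectra: the Eilenberg--Mac Lane
spectrum $H\F_2$, or the Morava $E$-theory of a formal group of height two in
characteristic two \cite{GH}. Only the first is needed in Section 4.
For a finite group $G$, a finite based $G$-complex $Y$ and a virtual real
representation $\alpha$, the {\em Borel homology and cohomology} groups are
$$\B_\alpha(Y)=\pi_0\,{\rm Map}(S^\alpha,E\wedge Y)^{hG},\qquad
\B^\alpha(Y)=\pi_0\,{\rm Map}(Y,S^\alpha\wedge E)^{hG}.$$
They have the usual exact sequences and Kronecker pairing
$\langle\ ,\ \rangle$. We write $\star$ for an unspecified $\alpha$, $*$ for an
unspecified integer, and $\iota$ for the canonical class of a sphere. Since $E$
is 2-local, an equivariant map that is an isomorphism on mod 2 homology is an
isomorphism on $\B_\star$ and $\B^\star$. For $E=H\F_2$ the groups depend only
on $\dim\alpha$.

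We use the groups $C$ and $G=C\times C'$, where $C$ and $C'$ have order two.
Let $\sigma_1$ and $\sigma_2$ be their sign representations, and let
$\sigma_3=\sigma_1\otimes\sigma_2$. The inclusion $S^0\to S^{\sigma_i}$ defines
the {\em Euler class} $a_i\in\B^{\sigma_i}(S^0)$. We regard $C$-spaces and their
classes as $G$-equivariant by letting $C'$ act trivially. If $Y$ is a $C$-complex,
then $G$ acts on $Y\wedge Y$, with $C$ acting diagonally and $C'$ exchanging the
factors. We write $\delta$ for the diagonal map.

\begin{lemma}[Localization]\label{loc}
The inclusion of a $C$-subcomplex containing the fixed set is an isomorphism on
$\B_\star$ and $\B^\star$ after inverting $a_1$. The diagonal
$\delta:Y\to Y\wedge Y$ of a $C$-complex is an isomorphism on $G$-equivariant
$\B_\star$ after inverting $a_2a_3$.
\end{lemma}
\proof The class $a_i$ vanishes on an orbit whose isotropy group acts trivially on
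$\sigma_i$. An isotropy group off the diagonal does not contain $C'$, so it acts
trivially on $\sigma_2$ or on $\sigma_3$. In both cases the class to be inverted
therefore acts nilpotently on the groups of the quotient complex.\endproof

The $E_\infty$ structure provides {\em external squares}. A nonequivariant class
$\xi\in\tilde E^q(Y)$ has a square $P\xi\in\B^{q+q\sigma_1}(Y\wedge Y)$, where $C$
exchanges the factors. A $C$-equivariant class $\beta\in\B_\alpha(Y)$ has a
$G$-equivariant square $P\beta\in\B_{\alpha+\alpha\otimes\sigma_2}(Y\wedge Y)$. Both
are natural for maps of spaces and send $\iota$ to $\iota$.

The next theorem summarizes what we need about Morava $E$-theory. For Part~1 see
\cite[Section 5]{HKR}, for Part 2 see \cite[Proposition 4.3]{Dr} and \cite{St},
and for Part 3 see \cite{GH}.

\begin{theorem}\label{Morava}
Let $E$ be Morava $E$-theory of height two at the prime $2$.
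\begin{enumerate}
\item The ring $E^*$ is torsion-free, even and $2$-periodic, and complex
representations have Thom classes. Let $x,y,z\in E^0(BG)$ correspond to
$a_1^2,a_2^2,a_3^2$. Then
$$E^*(BC)=E^*[x]/(xg(x)),\qquad E^*(BG)=E^*(BC)\otimes_{E^*}E^*(BC'),$$
where $g$ is a monic cubic and $g(0)$ is $2$ times a unit.
\item There is a homomorphism from $E^0(BG)$ to a two-dimensional regular local
ring $R$ whose maximal ideal is generated by $x$ and $y$. In $R$ we have
$z=\epsilon x+y$ and $2=\epsilon'xyz$ for some units $\epsilon,\epsilon'$.
\item There is a ring automorphism $\psi$ of $E$ that acts on $E^{-2i}(BC)$, and
so on $\pi_{2i}E$, as multiplication by $3^i$.
\end{enumerate}
\end{theorem}

Here $R$ is Drinfeld's ring of level two structures. Over it $z$ is the formal sum
of $x$ and $y$, and the 2-series $[2](t)$ is a unit multiple of
$t(t-x)(t-y)(t-z)$; this gives the two formulas. The automorphism $\psi$ is the
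central element 3 of the stabilizer group. It fixes $x$ because $[3](x)=x$ in
$E^0(BC)$.

\section{The deleted join of a manifold}
The aim of this section is Proposition \ref{main}, from which both of our bounds
follow.

Let $K$ be the one-point compactification of the cone
$\{u\in\R^n_{\geq0}:\supp u\in\Delta\}$. Apart from the base point, it has one
cell of dimension $|\tau|$ for each face $\tau$, including the empty face. Let
$K_i$ be its $i$-skeleton. The group $C$ acts on $J=K\wedge K$ by exchanging the
factors, with fixed set $K$. Filter $J$ by the subcomplexes
$$J_i=\{(u,v):|\supp u\cap\supp v|\leq i\}\cup\{\infty\},$$
whose fixed sets are the $K_i$. The bottom term $D=D(\Delta)=J_0$ is the suspension
of the deleted join. The map $(u,v)\mapsto u-v$ identifies it with the one-point
compactification of
$$\{f\in\R^n:\ \{w:f_w>0\}\in\Delta\ \mbox{ and }\ \{w:f_w<0\}\in\Delta\},$$
on which $C$ acts by $f\mapsto-f$. In particular $D(F)=S^{|F|\sigma_1}$ for a
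simplex $F$.

Put $T=J/D$, $T_i=J_i/D$ and $L_i=J_i/J_{i-1}$. Sorting pairs $(u,v)$ by the
intersection $\tau$ of their supports gives
\begin{equation}\label{layer}
L_i=\bigvee_{\tau\in\Delta,\ |\tau|=i}S^{i+i\sigma_1}\wedge D(\lk\tau).
\end{equation}
Suppose that $\Delta$ is a $d$-dimensional homology manifold. For each nonempty
face $\tau$ choose an orientation and a facet $F\supseteq\tau$. The inclusion
$D(F\setminus\tau)\subseteq D(\lk\tau)$ gives a $C$-map
$$\phi_\tau:S^{i+(d+1)\sigma_1}\to L_i,\qquad i=|\tau|.$$
On fixed sets it is the inclusion of the sphere of $\tau$ in $K_i/K_{i-1}$.
From now on we set
$$e=d+1\ \mbox{ if }E=H\F_2,\qquad e=d\ \mbox{ if $E$ is Morava $E$-theory},$$
and $A=\B_{*+e\sigma_1}(S^{(d+1)\sigma_1})$.

For $E=H\F_2$ we have $A=\F_2[a_1]$. For Morava $E$-theory, $A$ is generated by
$a_1$ over $E^*(BC)$, and multiplication by $a_1$ identifies it with the ideal
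$xE^*(BC)\cong E^*[x]/(g)$. This follows from the cofibration
$C_+\to S^0\to S^{\sigma_1}$ and the Thom isomorphism for $2\sigma_1$. In this
case $A$ is torsion-free and even, and $x$ acts injectively on it. So in both
cases $A$ embeds in the corresponding group $A'$ with $a_1$ inverted.

\begin{lemma}\label{link}
Let $\Gamma$ be a homology manifold of dimension $b\geq-1$ that has the mod $2$
homology of a point or of $S^b$, and let $F$ be a facet. Then $D(F)\to D(\Gamma)$
is an isomorphism on mod $2$ homology.
\end{lemma}

\begin{lemma}\label{ss}
Let $\Delta$ be a homology manifold of dimension $d\geq0$.
\begin{enumerate}
\item The first page of the spectral sequence of the filtration $\{T_i\}$ for
$\B_{*+e\sigma_1}(T)$ is the simplicial chain complex of $\Delta$ with coefficients in $A$.
The inclusion $A\subseteq A'$ extends to a map to an Atiyah--Hirzebruch spectral
sequence of $\Delta$ with coefficients $A'$.
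\item For $E=H\F_2$ the spectral sequence degenerates at the second page. Thus
$\B_*(T)$ is a free $\F_2[a_1]$-module, with $\dim H_i(\Delta;\F_2)$ generators
in degree $i+d+2$ for each $i$.
\end{enumerate}
\end{lemma}

\smallskip\noindent{\it Proof of Lemmas \ref{link} and \ref{ss}: \ }
We use a joint induction on the dimension. Lemma \ref{link} is trivial for $b=-1$.

Assume Lemma \ref{link} in dimensions less than $d$. It applies to the links in
Eq.~(\ref{layer}), so the maps $\phi_\tau$ identify the first page with one copy
of $A$ for each nonempty face. By Lemma \ref{loc}, after inverting $a_1$ the
spectral sequence becomes that of the fixed set $K/K_0$ filtered by skeleta. The
action on this set is trivial, so we obtain an Atiyah--Hirzebruch spectral
sequence. Since $A\subseteq A'$, the first differential is the simplicial
boundary. For $E=H\F_2$ the localized sequence degenerates, and the second page
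$H_*(\Delta;\F_2)\otimes A$ embeds in it. This proves Lemma \ref{ss} in dimension $d$.

Now let $\Gamma$ have dimension $b=d$, take $E=H\F_2$, and form $J$, $D$ and $T$
from $\Gamma$. Note that $a_1$ lowers homological degree by one. If $\Gamma$ is
acyclic, then $\B_*(J)=0$. Otherwise $J$ has the homology of $S^{2b+2}$, and
$\B_*(J)$ is free on one generator of degree $2b+2$. Its image in $\B_*(T)$ is
nonzero, because $K\to K/K_0$ is injective in homology. As $2b+2$ is the top
degree of $\B_*(T)$, this image is part of a basis. In either case Lemma \ref{ss}
and the exact sequence of $D\to J\to T$ show that $\B_*(D)$ is free on one
generator of degree $b+1$.

The same is true of $\B_*(D(F))$. The inclusion $D(F)\to D$ is the identity on
fixed sets, so it is nonzero on $\B_*$, and hence an isomorphism. The exact
sequence
$$\cdots\to\B_{i+1}(Y)\stackrel{a_1}{\longrightarrow}\B_i(Y)\to
\tilde H_i(Y;\F_2)\to\cdots$$
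and the five lemma finish the proof.\endproof

The number of vertices enters through the following map.

\begin{lemma}\label{mu}
If $[n]\notin\Delta$, there is a $G$-map
$\mu:D\wedge D\to S^{(n-1)\sigma_3}\wedge D$ such that $\mu\delta$ is the
inclusion $f\mapsto(0,f)$.
\end{lemma}
\proof For finite points $f,g\in D$ put
$$h=\tfrac12(f+g),\qquad
\eta=\tfrac12\big(\max_w(f-g)_w-\min_w(f-g)_w\big),$$
and define $\rho\in\R^n$ by $\rho_w={\rm sgn}(h_w)\max(|h_w|-\eta,0)$.

Suppose $\rho_w>0$, that is, $h_w>\eta$. If $f-g$ has a nonnegative coordinate,
then all its coordinates are at least $-2\eta$, and so $f_w>0$. If not, then
$g_w>h_w>0$. Thus the positive support of $\rho$ lies in that of $f$ or in that of
$g$. The same holds for negative supports, so $\rho\in D$.

Let $\mu(f,g)=(f-g\bmod\R(1,\ldots,1),\ \rho)$. This map is continuous,
equivariant and positively homogeneous, and $\mu(f,f)=(0,f)$. If $\mu(f,g)=0$,
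then $\eta=0$ and $h=0$. So $f=-g$ is constant, and it is zero since
$[n]\notin\Delta$. Hence $\mu$ is proper and extends to the
compactifications.\endproof

Fix $j\geq1$ and put $q=j+1$. For an integral $j$-chain $c=\sum c_\tau\tau$, let
$$\phi:S^{q+e\sigma_1}\to L_q$$
be the restriction of $\sum c_\tau\phi_\tau$, the sum being formed in a trivial
coordinate. Let $\pi:T_q\to L_q$ be the quotient map. We say that $c$ {\em lifts}
if $\phi_*\iota=\pi_*\beta$ for some $\beta\in\B_{q+e\sigma_1}(T_q)$. This means
that $c$, times the generator of $A$, is a permanent cycle in Lemma \ref{ss}.

An integral $j$-cochain $\xi$ defines a class in $\tilde E^q(K_q/K_{q-1})$. We say
that $\xi$ {\em lifts} if this class extends to some
$\hat\xi\in\tilde E^q(K/K_{q-1})$. This means that $\xi$ is a permanent cycle in
the Atiyah--Hirzebruch spectral sequence for $E^*(\Delta)$.

We write $S(r\sigma_1)$ for the unit sphere of $r\sigma_1$. Note that $a_1^r$
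vanishes on it.

\begin{proposition}\label{main}
Let $\Delta$ be a $d$-dimensional homology manifold with $n$ vertices that is not
a simplex. Suppose that $c$ and $\xi$ lift, and let $N=\langle\xi,c\rangle$. Then
for every large $r$ there is a class $\kappa$ in the $G$-equivariant ring
$\B^\star(S(r\sigma_1)_+)$ such that
\begin{equation}\label{rel}
a_2^{\,q}\,a_3^{\,e}\,\kappa\equiv N\,a_1^{\,r+q-e}\,a_2\,a_3^{\,n-1},
\end{equation}
where $\equiv$ means equality after multiplication by a power of $a_2a_3$.
\end{proposition}

\proof We first construct a cohomology class of $\Sigma D$. Let
$$J'=(K\wedge K_{q-1})\cup(K_{q-1}\wedge K).$$
Then $P\hat\xi\in\B^\star(J/J')$. We have $J'\subseteq J_{q-1}$, and these two
complexes have the same fixed set. By Lemma \ref{loc}, for some $r$ there is a
class $\theta\in\B^\star(J/J_{q-1})$ whose pullback to $J/J'$ is $a_1^rP\hat\xi$.

Pull $\theta$ back along $\phi$ and restrict it to the fixed sphere $S^q$. The
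pullback of $\hat\xi$ to this sphere is $N\iota$, which is the pullback of $\iota$
under a map of degree $N$. Since $\delta^*P\iota=a_1^q\iota$, naturality gives
$a_1^e\phi^*\theta=Na_1^{r+q}\iota$. Multiplying $\theta$ by a power of $a_1$ and
increasing $r$ accordingly, we get for every large $r$ that
\begin{equation}\label{theta}
\langle\theta,\phi_*\iota\rangle=Na_1^{r+q-e}.
\end{equation}
Consider the cofibration $J\to T\stackrel{\partial}{\longrightarrow}\Sigma D$.
The pullback of $\theta$ to $J$ is divisible by $a_1^r$, so it vanishes on
$S(r\sigma_1)_+\wedge J$. Hence there is a class
$\zeta\in\B^\star(S(r\sigma_1)_+\wedge\Sigma D)$ such that $\partial^*\zeta$ is the
pullback of $\theta$.

Next, suspend the map of Lemma \ref{mu}. Since $S^1\wedge S^1=S^{1+\sigma_2}$, we
obtain
$$\bar\mu:\Sigma D\wedge\Sigma D\to S^{\sigma_2+(n-1)\sigma_3}\wedge\Sigma D,$$
and $\bar\mu_*\delta_*$ is multiplication by $a_2a_3^{n-1}$. Let $\beta$ be a lift
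of $c$, and define
$$\kappa=\langle\zeta,\ \bar\mu_*P(\partial_*\beta)\rangle.$$
By Lemma \ref{loc} there are $s\geq0$ and $\gamma\in\B_\star(T_q)$ with
$\delta_*\gamma=(a_2a_3)^sP\beta$. Applying $\partial\wedge\partial$ yields
\begin{equation}\label{kappa}
(a_2a_3)^s\kappa=a_2a_3^{n-1}\langle\zeta,\partial_*\gamma\rangle
=a_2a_3^{n-1}\langle\theta,\pi_*\gamma\rangle.
\end{equation}
Applying $\pi\wedge\pi$ instead yields
$\delta_*\pi_*\gamma=(a_2a_3)^sP(\phi_*\iota)$. The diagonal of $S^{q+e\sigma_1}$
has normal representation $q\sigma_2+e\sigma_3$, so
$\delta_*\phi_*\iota=a_2^qa_3^eP(\phi_*\iota)$. Comparing the two formulas and
using Lemma \ref{loc} for $L_q$, we find
$$a_2^qa_3^e\,\pi_*\gamma\equiv(a_2a_3)^s\phi_*\iota.$$
Pair this with $\theta$, and substitute Eqs.~(\ref{theta}) and (\ref{kappa}).
\endproof

\section{Mod 2 homology: the Hopf--Stiefel bound}
In this section $E=H\F_2$. We prove our first bound and draw its consequences for
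closed manifolds.

\begin{theorem}\label{mod2}
Let $\Delta$ be a $d$-dimensional homology manifold with $n$ vertices, and suppose
that $H_j(\Delta;\F_2)\neq0$ for some $0<j<d$. Then
$$n\geq d+2+j\circ(d-j).$$
If $\Delta$ is closed, then $n\geq d+3+j\circ(d-j)$.
\end{theorem}

\proof The complex is not a simplex, so $n\geq d+2$. Choose an integral $j$-chain
$c$ and an integral $j$-cochain $\xi$ that reduce mod 2 to a cycle and a cocycle
with nonzero pairing. Then $\xi$ lifts, $c$ lifts by Lemma \ref{ss}, and $N$ is odd.

The ring in Proposition \ref{main} is
$$H^*(\R P^{r-1}\times\R P^\infty;\F_2)=\F_2[a_1,a_2]/(a_1^r),$$
and $a_3=a_1+a_2$. Neither $a_2$ nor $a_3$ is a zero divisor in it. As $q=j+1$ and
$e=d+1$, Eq.~(\ref{rel}) gives
$$a_1^{\,r-(d-j)}(a_1+a_2)^{n-d-2}\in(a_1^r,\,a_2^j)\subset\F_2[a_1,a_2].$$
Therefore $(a_1+a_2)^{n-d-2}\in(a_1^{d-j},a_2^j)$, which is the first assertion.

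Now let $\Delta$ be closed, and delete a vertex $v$ together with all faces
containing it. The resulting complex $\Delta\setminus v$ is pure of dimension $d$,
because every $(d-1)$-face of $\Delta$ lies in two facets. Each of its links is
either a link of $\Delta$ or a homology sphere with one vertex deleted, and the
latter is acyclic. So $\Delta\setminus v$ is a homology manifold with $n-1$ vertices.
Moreover, $H_j(\Delta,\Delta\setminus v;\F_2)=\tilde H_{j-1}(\lk v;\F_2)=0$, whence
$H_j(\Delta\setminus v;\F_2)\neq0$. Apply the first assertion to
$\Delta\setminus v$.\endproof

By Eq.~(\ref{HS}), the degree $j$ can be eliminated from the bound.

\begin{corollary}\label{sphere}
Let $2^a<d$. A closed connected $d$-dimensional homology manifold with fewer than
$d+3+2^a$ vertices has the mod $2$ homology of a sphere. In particular, if
$d=2^a+1\geq3$, then the least number of vertices of a closed connected
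triangulated $d$-manifold that is not a mod $2$ homology sphere is $2d+2$ or $2d+3$.
\end{corollary}

The upper bound in the last sentence is K\"uhnel's example \cite{Ku}. In dimensions
9, 17 and 33 the corollary requires 20, 36 and 68 vertices, whereas
\cite{BK} requires 18, 30 and 54. Similarly, a closed $2k$-manifold with nonzero
middle Betti number mod 2 has at least
$$2k+3+2^{\lceil\log_2k\rceil}$$
vertices. Thus for $k$ slightly above a power of two, the threshold $3k+3$ of
\cite[Section 4]{NS} is too small by almost $k$.

\section{Rational homology in the presence of torsion}
We now take $E$ to be Morava $E$-theory and obtain a bound that does not depend on
the binary expansion of $d$. Torsion is the main obstacle, since it can keep
cycles and cocycles from lifting. Theorem \ref{mod2} confines it to a narrow range
of degrees, and the operation $\psi$ then limits its effect.

\begin{theorem}\label{rational}
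Let $\Delta$ be a $d$-dimensional homology manifold with $n$ vertices, and suppose
that $H_j(\Delta;\Q)\neq0$ for some $0<j<d$. Then
$$n>\frac{29}{19}\,d-2\log_2d.$$
Moreover, if $\omega$ is the order of the $2$-primary torsion subgroup of
$H_*(\Delta;\Z)$, then $n>2d-22\log_2d-6\log_2\omega$.
\end{theorem}

We need two lemmas. Write $\nu$ for the 2-adic valuation. Let $2^{t_i}$ be the
exponent of the 2-primary torsion of $H_i(\Delta;\Z)$, and put
\begin{equation}\label{t}
t=\sum_{i\geq1}\Big(\min\{t_{j-2i-1},\,\nu(3^i-1)\}
+\min\{t_{j+2i},\,\nu(3^i-1)\}\Big).
\end{equation}

\begin{lemma}\label{lift}
There are a $j$-cycle $c$ and a $j$-cocycle $\xi$ that lift and satisfy
$\langle\xi,c\rangle=2^t$.
\end{lemma}

\proof Since $H_j(\Delta;\Q)\neq0$, there are an integral cycle $c$ and an integral
cocycle $\xi$ with pairing 1.

Consider the spectral sequence of Lemma \ref{ss}. As $A$ is torsion-free, its second
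page is $H_*(\Delta;\Z)\otimes A$. It maps to the rationalization of an
Atiyah--Hirzebruch spectral sequence, which degenerates. On the second page the
kernel of this map is the torsion subgroup. By induction on the page, every
differential takes values in a subquotient of that torsion subgroup.

Differentials of even length vanish because $A$ is even. Suppose that a multiple
$c'$ of $c\otimes a_1$ survives to page $2i+1$. Its differential lies in a
subquotient of the torsion of $H_{j-2i-1}(\Delta;\Z)\otimes a_1E^{-2i}(BC)$, so it is
killed by $2^{t_{j-2i-1}}$. The automorphism $\psi$ acts on the spectral sequence.
It fixes $c'$ and acts on the target as multiplication by $3^i$. So the
differential is also killed by $3^i-1$. Hence $c'$ survives to the next page after
multiplication by 2 to the power $\min\{t_{j-2i-1},\nu(3^i-1)\}$.

The same argument applies to $\xi$ in the Atiyah--Hirzebruch spectral sequence for
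$E^*(\Delta)$. There the differential of length $2i+1$ lands in a subquotient of the
torsion of $H^{j+2i+1}(\Delta;\Z)\otimes\pi_{2i}E$, which is killed by
$2^{t_{j+2i}}$. The product of all the multipliers is $2^t$.\endproof

The second lemma takes the place of Eq.~(\ref{HS}). It is a form of the calculation
behind Davis's theorem \cite{Da}, with a weaker constant and a short proof.

\begin{lemma}\label{algebra}
Let $R$ be the ring in Theorem \ref{Morava}. If $u,v\geq1$ and $z^m\in(x^u,y^v)$
in $R$, then $u+v\leq m+1+11\log_2m$.
\end{lemma}

\proof After multiplying $x$ by a unit, we may assume $z=x+y$. Reducing modulo $x$
and modulo $y$ shows that $u,v\leq m$. So we may assume $m\geq2$. Let
$\ell=\lfloor\log_2m\rfloor$, let $L$ be the least power of two greater than
$2\ell$, and let $M$ be the least multiple of $L$ with $M\geq m$. Since
$L\leq4\ell$ and $M<m+L$, it suffices to prove that $u+v\leq M+L+3\ell$.

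If this fails, the interval $[M+\ell+1-v,\ u-2\ell-1]$ contains a multiple $i$ of
$L$. Then $0<i<M$, and
$$z^M\in I:=(x^{i+2\ell+1},\ y^{M-i+\ell+1}).$$
Modulo $I$, the element $z^M$ equals
$$w=\sum_{k=-\ell}^{2\ell}{M\choose i+k}x^{i+k}y^{M-i-k},$$
where terms with $i+k\notin[0,M]$ are omitted. Let $b=\nu{M\choose i}$. By Kummer's
theorem, $b\leq\log_2(M/L)$, and so $b\leq\ell$. Since $L$ divides $i$ and $M-i$,
for $0<k<L$ we have
$$\nu{M\choose i+k}=b+\nu(M-i)-\nu(k)>b,\qquad
\nu{M\choose i-k}=b+\nu(i)-\nu(k)>b.$$

The associated graded ring of $R$ is a polynomial ring in $x$ and $y$ over a field,
and $2$ is a unit times $xy(x+y)$. Hence the initial form of $w$ is a nonzero
scalar times
$$\big(xy(x+y)\big)^b\,x^iy^{M-i}.$$
This form involves the monomial $x^{i+2b}y^{M-i+b}$. The initial ideal of $I$ is
generated by the two monomials defining $I$, and neither of them divides this one.
So $w\notin I$, a contradiction.\endproof

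\smallskip\noindent{\it Proof of Theorem \ref{rational}: \ }
We first show that
\begin{equation}\label{goal}
n>2d-6t-22\log_2d.
\end{equation}
Put
$$u=\Big\lfloor\frac{d-j-1}2\Big\rfloor,\qquad v=\Big\lfloor\frac j2\Big\rfloor,
\qquad m=\Big\lfloor\frac{n-d}2\Big\rfloor.$$
If $\min(u,v)\leq t$, then $\min(j,d-j)\leq2t+2$, and Theorem \ref{mod2} gives
$n\geq2d-2t$. So assume that $u,v>t$.

Apply Proposition \ref{main} to the classes of Lemma \ref{lift}, with $r$ even. Here
$q=j+1$ and $e=d$, so
$$a_2^{\,j+1}a_3^{\,d}\,\kappa\equiv2^ta_1^{\,r-(d-j-1)}a_2\,a_3^{\,n-1}.$$
Multiply both sides by $a_2$, and if necessary by $a_1$ and $a_3$, to make all
exponents on the right even. The Thom isomorphisms turn the result into a relation
in $\B^0(S(r\sigma_1)_+)$. Since $E^*(BG)$ is even, the Gysin sequence identifies
this ring with $E^0(BG)/(x^{r/2})$. Up to units, the relation reads
$$y^{v+1}z^{\lfloor n/2\rfloor-m}\,\kappa'\equiv
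2^tx^{r/2-u}\,y\,z^{\lfloor n/2\rfloor}$$
for some $\kappa'$, where $\equiv$ now allows multiplication by a power of $yz$.

Map this relation to $R/(x^{r/2})$, in which $y$ and $z$ are not zero divisors. We
get $2^tx^{r/2-u}z^m\in(x^{r/2},y^v)$. Since $x,y$ is a regular sequence,
$2^tz^m\in(x^u,y^v)$. As $2$ is a unit times $xyz$, it follows that
$$z^{m+t}\in(x^{u-t},\,y^{v-t}).$$
Now $u+v\geq(d-3)/2$, so Lemma \ref{algebra} yields
$$n\geq2d-5-6t-22\log_2(m+t).$$
If $n\leq2d-6t$, then $m+t\leq d/2$, and Eq.~(\ref{goal}) follows. If $n>2d-6t$, it
holds trivially.

By Eq.~(\ref{t}), $t\leq\sum_it_i\leq\log_2\omega$. This proves the second assertion
of the theorem.

For the first, let $p=n-d-2$. By Theorem \ref{mod2}, every $0<i<d$ with
$H_i(\Delta;\F_2)\neq0$ satisfies $d-p\leq i\leq p$. This applies to $j$ and to
every $i$ with t_i>0. Hence the first minimum in Eq.~(\ref{t}) vanishes unless
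$2i\leq j-d+p$, and the second vanishes unless $2i\leq p-j$. Since
$\nu(3^i-1)\leq2+\nu(i)$, the sum of the numbers $\nu(3^i-1)$ over $1\leq i\leq k$ is
at most $3k$. Therefore
$$t\leq\tfrac32(j-d+p)+\tfrac32(p-j)=\tfrac32(2p-d).$$
Substituting in Eq.~(\ref{goal}) gives $19p>10d-2-22\log_2d$. Thus
$n=p+d+2>\frac{29}{19}d-2\log_2d$.\endproof

One consequence is a finiteness statement that extends the restriction
$d\in\{2,4,8,16\}$ in the equality case of \cite{BK}.

\begin{corollary}
For every constant $b$, only finitely many homology manifolds, of all dimensions
$d$ together, have at most $3d/2+b$ vertices and a nonzero rational Betti number in
some degree $0<j<d$.
\end{corollary}

We close by comparing our bounds with the known examples. The closed case of
Theorem \ref{mod2} holds with equality for the following triangulations:
\begin{itemize}
\item the 6-vertex real and the 9-vertex complex projective plane, and the 15-vertex
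8-manifolds of Brehm and K\"uhnel (see \cite{Lutz});
\item Gaifullin's 27-vertex 16-manifolds \cite{Ga};
\item Lutz's 12-vertex $S^2\times S^3$ and 13-vertex $S^3\times S^3$ \cite{Lutz},
for which $2\circ3=3\circ3=4$.
\end{itemize}
Deleting a vertex from any of these gives equality in the bound for manifolds with
boundary.

On the other hand, $S^j\times S^{d-j}$ can always be triangulated with $2d+4$
vertices \cite{KN}. So the best possible leading constant in Theorem
\ref{rational} lies between $29/19$ and $2$. By that theorem, a counterexample to
the following conjecture would need 2-torsion of exponential order. We have not
been able to rule this out.

\begin{conjecture}
For every $\epsilon>0$ and all large $d$, a triangulated $d$-manifold with a nonzero
rational Betti number in some degree $0<j<d$ has at least $(2-\epsilon)d$ vertices.
\end{conjecture}

\end{document}
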